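\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\p}{\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\PP}{{\bf P}}
\newcommand{\OO}{{\cal O}}
\newcommand{\EE}{{\cal E}}
\newcommand{\UU}{{\cal U}}

\begin{document}

\begin{center}
{\Large\bf ON FINITE TIME SINGULARITIES AND FLOPS\\[4pt] FOR THE ANOMALY FLOW}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that the Anomaly flow with zero slope parameter can degenerate in finite time on a K\"ahler Calabi-Yau threefold, even when its balanced class contains a Ricci-flat K\"ahler metric. For any $(-1,-1)$-curve in a compact balanced Calabi-Yau threefold, and in any balanced class, we construct solutions which contract the curve in finite time, at infinitely many different rates. For the odd rates, the flow continues through the singularity on the flopped threefold. In particular, it can carry the quintic to a non-K\"ahler manifold of different topology.
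\end{abstract}

\section{Introduction}

The Strominger system \cite{S} asks for a Hermitian metric $\om$ on a compact threefold $X$, with a nowhere vanishing holomorphic $3$-form $\Omega$, which is conformally balanced, $d(\|\Omega\|_\om\om^2)=0$, and satisfies an anomaly cancellation equation. Fu and Yau \cite{FY} solved it on torus fibrations over $K3$ surfaces by reducing it to a scalar equation. Phong, Picard, and Zhang \cite{PPZ1} studied this equation in all dimensions, and isolated non-degeneracy as the main difficulty. The scalar equation has since been solved \cite{CHZ,PPZ2}.

\medskip
For general $X$ no scalar reduction is available. Its place is taken by the Anomaly flow of \cite{PPZ3}, which preserves the conformally balanced condition and recovers the Fu-Yau solutions \cite{PPZ4}. The question of non-degeneracy becomes the question of whether this flow exists for all time. The basic case is that of zero slope parameter $\alpha'$, also called the Type IIB flow:
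\begin{equation}\label{AF}
\p_t(\|\Omega\|_\om\,\om^2)=\ddb\om,\qquad d(\|\Omega\|_\om\,\om^2)=0 .
\end{equation}
It preserves the balanced class $[\|\Omega\|_\om\om^2]\in H^{2,2}_{BC}(X)$, and its stationary points are the Ricci-flat K\"ahler metrics. It exists for all time and converges when $\|\Omega\|_\om\om^2$ is initially the square of a K\"ahler form \cite{PPZ5}, and when the initial metric is close to a Calabi-Yau metric \cite{BV}. Extension criteria are given in \cite{FPPZ}. Finite time singularities of Anomaly flows have been found in symmetric reductions on non-K\"ahler manifolds \cite{PPZ6,FHP}.

To our knowledge, it has remained open whether (\ref{AF}) can become singular on a K\"ahler manifold, and in particular whether it converges for all initial data in the square of a K\"ahler class. For the pluriclosed flow, which preserves the equation $\ddb\om=0$ instead, Streets \cite{St} has recently proved convergence on K\"ahler Calabi-Yau manifolds from arbitrary initial data.

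\medskip
We show that the Anomaly flow behaves differently. A $(-1,-1)$-curve is a smooth rational curve with normal bundle $\OO(-1)\oplus\OO(-1)$.

\begin{theorem}\label{main1}
Let $(X,\Omega)$ be as above, with a conformally balanced metric $\om_b$ and a $(-1,-1)$-curve $\Sigma$. Let $j\geq2$ be an integer. Then there is a smooth solution of (\ref{AF}) on $X\times[0,T)$, $T<\infty$, in the balanced class of $\om_b$, with the following properties as $t\to T$.

{\rm(a)} $\int_\Sigma\om(t)=(a+o(1))(T-t)^j$ for some $a>0$, and $\sup_X|Rm|$ is comparable to $(T-t)^{-j}$. The rescaled metrics $(T-t)^{-j}\om(t)$, based on $\Sigma$, converge smoothly to a Candelas-de la Ossa metric on the resolved conifold.

{\rm(b)} $\|\Omega\|_{\om(t)}$ stays between two positive constants.

{\rm(c)} $\om(t)$ converges smoothly on $X\setminus\Sigma$, and $(X,\om(t))$ converges in the Gromov-Hausdorff sense to a metric on the nodal space $X/\Sigma$.

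\noindent The initial metric can be taken equal to $\om_b$ outside any given neighborhood of $\Sigma$.
\end{theorem}

\begin{theorem}\label{main2}
Suppose that $j$ is odd, and let $X'\supset\Sigma'$ be the flop of $X$ along $\Sigma$. Then the solution continues as a smooth solution of (\ref{AF}) on $X'\times(T,T']$ for some $T'>T$. It is smooth across $t=T$ on $X\setminus\Sigma=X'\setminus\Sigma'$. As $t\downarrow T$, properties {\rm(a)--(c)} hold with $X',\Sigma',t-T$ in place of $X,\Sigma,T-t$, and with the same limit space.
\end{theorem}

For example, take a general quintic $X$, its Calabi-Yau metric $\om_b$, and a line $\Sigma$, which is a $(-1,-1)$-curve \cite{K}. The flow then becomes singular in a class which contains a stationary point. The group $H^2(X',{\bf Z})$ is generated by the proper transform $H'$ of a hyperplane section, with $H'\cdot\Sigma'=-1$ and $H'^3=4$. So $X'$ is not K\"ahler and is not homotopy equivalent to $X$. Applying the theorems to $X'$ gives solutions which go from $X'$ to the quintic. Neither the K\"ahler-Ricci flow nor the pluriclosed flow can do this, since both preserve the areas of curves when the canonical bundle is trivial. Theorem \ref{main2} is a counterpart for flops of the K\"ahler-Ricci flows through blow-downs and flips in \cite{FIK,SY}.

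\medskip
The mechanism is that the balanced class does not fix the area of $\Sigma$. To first order, this area is the value at the origin of a radial solution of the heat equation in the plane, and such a solution can pass through zero. We build an approximate solution from this observation and the metrics of Candelas and de la Ossa \cite{CO}. We place it in $X$ by a variant of the gluing of Fu, Li, and Yau \cite{FLY}; see also \cite{GS}, and \cite{FG} for symmetric stationary solutions on the conifold. Producing a Type II singularity from a higher mode on a cone, with the lower modes removed by a topological argument, is an idea of Vel\'azquez \cite{V}, used for the Ricci flow by Stolarski \cite{Sto}. Our weighted estimate is proved by blow-up at several scales, in the spirit of Brendle and Kapouleas \cite{BK}.

Three features of the present problem need additional arguments. The solutions have no symmetry. Only $\ddb$-exact changes of the initial data are allowed. Finally, the conifold is borderline for Hardy's inequality, so weights alone cannot exclude a logarithmic mode. We exclude it by an exact conservation law of (\ref{AF}). The results concern $\alpha'=0$ only, and we make no claim that these singularities are stable.

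\section{The Anomaly Flow}

Set $\Psi=\|\Omega\|_\om\om^2$. In holomorphic coordinates in which $\Omega$ has constant coefficient, a real $(2,2)$-form is a Hermitian matrix $G^{a\bar b}$. Up to a constant, $\Psi$ corresponds to $(\det g)^{1/2}g^{a\bar b}$, whose adjugate is $g$. Thus $\om\mapsto\Psi$ is a bijection onto positive $(2,2)$-forms, with inverse $\om=Q(\Psi)$, where $Q$ is a homogeneous quadratic bundle map depending only on $\Omega$. The flow is
\begin{equation}\label{flow}
\p_t\Psi=\ddb Q(\Psi),\qquad d\Psi=0 .
\end{equation}
The constraint reads $\p_aG^{a\bar b}=0$. Up to a constant factor in time, (\ref{flow}) is therefore
\begin{equation}\label{coord}
\p_tG^{a\bar b}=\p_c\p_{\bar d}\big(G^{c\bar d}G^{a\bar b}-G^{a\bar d}G^{c\bar b}\big)
=G^{c\bar d}\p_c\p_{\bar d}G^{a\bar b}-\p_cG^{a\bar d}\,\p_{\bar d}G^{c\bar b}.
\end{equation}
Every smooth closed positive form is the initial value of a unique short time solution of (\ref{flow}) \cite{PPZ3,FP}. Since (\ref{coord}) is strictly parabolic, solutions depend continuously on their initial values. If $\Psi(t)$ is a solution and $c>0$, then so is $c\Psi(ct)$.

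\subsection{The linearization}

Let $\om$ be K\"ahler with $\|\Omega\|_\om=\frac12$. A variation $\dot\om$ changes $\Psi$ by $h=\om\wedge\dot\om-\frac14(\Lambda\dot\om)\om^2$, and $\Lambda h=\dot\om$. Hence
\begin{equation}\label{Qexp}
Q(\tfrac12\om^2+h)=\om+\Lambda h+Q(h).
\end{equation}
By the K\"ahler identities, the linearized flow on closed forms is
\begin{equation}\label{lin}
\p_th=\ddb\Lambda h=-\tfrac12\Delta_dh,\qquad \Delta_d=dd^*+d^*d .
\end{equation}

\subsection{The conifold}

Let $N$ be the total space of $\OO(-1)^{\oplus2}\to\PP^1$, with zero section $\Sigma$. The punctured conifold $Y=N\setminus\Sigma$ is the ${\bf C}^*$-bundle of $\OO(-1,-1)$ over $\PP^1\times\PP^1$. Exchanging the two factors gives the other small resolution $N'=Y\cup\Sigma'$. Let $s$ be the squared fiber norm, $y=\log s$, and let primes on functions denote $\p_y$. We have $\ddb y=\theta_1+\theta_2$, where $\theta_1,\theta_2$ are the Fubini-Study forms of the two factors, of area $2\pi$. Set
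\[
\theta_0=i\p y\wedge\bar\p y,\qquad \eta=\theta_1-\theta_2 .
\]
The forms $\theta_1$ and $s^2\theta_2$ are smooth on $N$. The form $\eta$ is locally integrable, and closed as a current, on both $N$ and $N'$.

For functions $A,B,E$ of $y$, define closed $(2,2)$-forms
\[
[A,B]=(A+B)\,\theta_1\wedge\theta_2+\theta_0\wedge(A'\theta_1+B'\theta_2),\qquad \langle E\rangle=[E,-E].
\]
Then $\ddb(f_1\theta_1+f_2\theta_2)=[f_1',f_2']$. If $A,B$ are smooth in $s$, with $A=O(s)$ and $B=O(s^2)$, then $[A,B]$ is smooth on $N$. If they also have compact support, then $[A,B]$ is $\ddb$ of a smooth compactly supported form. Indeed, take $f_1,f_2$ with compact support, and subtract $f_2|_\Sigma\,\ddb(\zeta y)$ from the potential, where $\zeta$ is a cutoff equal to $1$ near $\Sigma$.

Normalize the standard holomorphic volume form $\Omega_N$ so that its norm for the metric $a\theta_1+b\theta_2+c\theta_0$ is $\frac12s(abc)^{-1/2}$. Then
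\begin{equation}\label{Qsym}
Q[A,B]=s^{-2}\big\{(A+B)(A'\theta_1+B'\theta_2)+A'B'\theta_0\big\}.
\end{equation}
For $k\in{\bf R}$, define $\sigma=\sigma_k(y)>0$ by $\sigma^2(|k|+\frac23\sigma)=s^2$. With $k_\pm=\max(\pm k,0)$, set
\[
\om_k=(\sigma+k_+)\theta_1+(\sigma+k_-)\theta_2+\sigma'\theta_0,\qquad
\Psi_k=\tfrac12\om_k^2=\big[k_+\sigma+\tfrac12\sigma^2,\ k_-\sigma+\tfrac12\sigma^2\big].
\]
These are the Ricci-flat K\"ahler metrics of \cite{CO}, and $\|\Omega_N\|_{\om_k}=\frac12$. The metric $\om_k$ is smooth on $N$ if $k>0$ and on $N'$ if $k<0$, and the exceptional curve has area $2\pi|k|$. The metric $\om_0$ is a cone over $S^2\times S^3$, with radius $r=\sqrt{3\sigma_0}$. Let $D_\ell$ be multiplication by $\ell^{3/2}$ in the fibers. Then $D_\ell^*r=\ell r$ and $D_\ell^*\om_k=\ell^2\om_{k/\ell^2}$.

Put $\rho=(r^2+|k|)^{1/2}$. From now on, a tensor is said to be $O(F)$ if its $l$-th covariant derivative is bounded by $C_lF\rho^{-l}$ for each $l\geq0$. Scaling to $|k|=1$ shows that $\om_k$ has bounded geometry at scale $\rho$, that $\sigma_k+|k|$ is comparable to $\rho^2$, and that $\p_k\Psi_k=O(\rho^{-2})$. Where $r^2\geq|k|$ we have $\sigma_k=\sigma_0-\frac12|k|+O(k^2\rho^{-2})$, and
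\begin{equation}\label{asym}
\om_k=\om_0+O(|k|\rho^{-2}),\qquad \p_k\Psi_k=\langle\tfrac12\sigma_0\rangle+O(|k|\rho^{-4}).
\end{equation}
On the cone, (\ref{Qexp}) and (\ref{Qsym}) give $\Lambda\langle E\rangle=E_\sigma\,\eta$. Since $\sigma_0'=\frac23\sigma_0$, it follows that
\begin{equation}\label{radial}
\ddb\Lambda\langle E\rangle=\langle\tfrac23\sigma E_{\sigma\sigma}\rangle,\qquad
\Lambda\,\ddb(\varphi\eta)=\tfrac12\big(\varphi_{rr}+r^{-1}\varphi_r\big)\eta\quad\text{for }\varphi=\varphi(r).
\end{equation}

\section{The Approximate Solution}

We put the singular time at $t=0$, and set
\[
k=k(t)=(-t)^j,\qquad \rho=(r^2+|t|^j)^{1/2},\qquad R=(r^2+|t|)^{1/2}.
\]
Positive times are considered only when $j$ is odd. Let $\Psi_b=\|\Omega\|_{\om_b}\om_b^2$. By the scaling symmetry of (\ref{flow}), we may multiply $\Psi_b$ by a positive constant.

\begin{theorem}\label{approx}
After such a scaling, there are an identification of $(X,\Omega)$ with $(N,\Omega_N)$ near $\Sigma$, and closed positive $(2,2)$-forms $\hat\Psi(t)$ for small $|t|$, with the following properties. For $t<0$, $\hat\Psi(t)$ is smooth on $X$, lies in the class of $\Psi_b$, and equals $\Psi_b$ outside a given neighborhood of $\Sigma$. For $t>0$ it is smooth on $X'$. It is continuous in $t$ with values in $C^\infty(X\setminus\Sigma)$. Near the exceptional curve,
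\begin{equation}\label{close}
\hat\Psi(t)=\Psi_{k(t)}+O(R^{2j-2}),
\end{equation}
and everywhere, for $t\neq0$,
\begin{equation}\label{error}
\p_t\hat\Psi=O(\rho^{-2}),\qquad
\EE:=\ddb Q(\hat\Psi)-\p_t\hat\Psi=O(R^{4j-2}\rho^{-4}).
\end{equation}
\end{theorem}

Here $r$ is extended to a smooth function $X\setminus\Sigma\to(0,\frac12]$, so that $\rho\leq R\leq1$. Norms on $X$ and $X'$ are taken with respect to $Q(\hat\Psi(t))$.

\medskip
\noindent{\it Proof.} A neighborhood of $\Sigma$ is biholomorphic to a neighborhood of the zero section of $N$ \cite{L}. Write $\Omega=f\Omega_N$ there, and let $\xi$ be the holomorphic Euler field of the fibers. The function $v(x)=\int_0^12\mu f(\mu x)\,d\mu$ solves $v+\frac12\xi v=f$ and is a nonzero constant on $\Sigma$. The map $x\mapsto v(x)^{1/2}x$ pulls $\Omega_N$ back to $(v+\frac12\xi v)\Omega_N$. So we may assume that $\Omega=\Omega_N$ on a small neighborhood $U=\{s<3s_0\}$.

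\smallskip
{\it Step 1: a conical background.} The set $U$ retracts to $\PP^1$, and maps properly to a Stein space with fibers of dimension at most $1$. Hence $H^4(U,{\bf R})$, $H^{0,3}(U)$, and $H^{1,2}(U)$ vanish, and $\Psi_b=\ddb\psi$ on $U$ for a real form $\psi$. Under multiplication by $\mu\in{\bf C}$ in the fibers, $\mu^*\Psi_b$ vanishes to second order at $\mu=0$. The Taylor polynomial of degree $1$ of $\mu^*\psi$ is therefore $\p\bar\p$-closed. Subtracting it, we may assume that $\mu^*\psi$ also vanishes to second order.

Let $\zeta$ be a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $F(s)$ be nondecreasing, equal to $\frac12\sigma_0^2$ for $s\leq2$, and constant for $s\geq3$. Put $F_\epsilon=F(s/\epsilon)\zeta(s/s_0)$ and
\[
\Psi_*=\Psi_b-\ddb\big(\zeta(s/\epsilon)\psi\big)+K\epsilon\,[F_\epsilon,F_\epsilon].
\]
Pull back from $\{\epsilon\leq s\leq2\epsilon\}$ to $\{1\leq s\leq2\}$ and divide by $\epsilon$. The first two terms stay bounded as $\epsilon\to0$, and the last becomes $K\Psi_0$. So $\Psi_*>0$ there if $K$ is large. On $\{2\epsilon\leq s\leq s_0\}$ we have $\Psi_*\geq\Psi_b$. On $\{s\geq s_0\}$ the last term tends to $0$ with $\epsilon$. On $\{s\leq\epsilon\}$, $\Psi_*$ is a positive multiple of $\Psi_0$. Thus $\Psi_*>0$ on $X\setminus\Sigma$ for small $\epsilon$. We scale so that $\Psi_*=\Psi_0$ near $\Sigma$.

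\smallskip
{\it Step 2: the local model.} Let $b_0=\frac12$ and $\frac23(i+1)(i+2)b_{i+1}=-(j-i)b_i$, and set
\[
Z(\sigma,t)=\sum_{i=1}^jb_i(-t)^{j-i}\sigma^{i+1}.
\]
Then $E=\frac12k(t)\sigma+Z$ solves $E_t=\frac23\sigma E_{\sigma\sigma}$. Our model is
\[
\Psi_k+\Upsilon=[A,B],\qquad \Upsilon=\langle Z(\sigma_k,t)\rangle .
\]
For $k\neq0$, $\sigma_k$ is a smooth function of $s$ which vanishes at $s=0$. So the model is smooth on $N$ or $N'$. By scaling, $\langle\sigma_k^{i+1}\rangle=O(\rho^{2i-2})$, and hence $\Upsilon=O(R^{2j-2})$. By (\ref{Qexp}), the error of the model is
\[
\Big\{\ddb\Lambda_{\om_k}\Upsilon-\dot k\,\p_k\Psi_k-\langle Z_t\rangle\Big\}
+\ddb Q(\Upsilon)-\dot k\,\langle Z_\sigma\,\p_k\sigma_k\rangle .
\]
The last two terms are $O(R^{4j-4}\rho^{-2})$. Each term in braces is $O(R^{2j-2}\rho^{-2})$. Where $r^2\geq|k|$, we replace $\om_k,\sigma_k,\p_k\Psi_k$ by their conical values using (\ref{asym}). The resulting expression vanishes by (\ref{radial}) and the equation for $E$. So the sum in braces is $O(|k|R^{2j-2}\rho^{-4})$ there, and the same bound is immediate where $r^2\leq|k|$. Since $|k|\leq R^{2j}$ and $\rho\leq R$, this gives (\ref{error}) for the model.

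\smallskip
{\it Step 3.} Set
\[
\hat\Psi=\Psi_*+\big[\zeta(r/r_0)(A-\tfrac12\sigma_0^2),\ \zeta(r/r_0)(B-\tfrac12\sigma_0^2)\big].
\]
For $r_0$ small and $|t|\leq r_0^2$ this form is positive. It equals the model on $\{r\leq r_0\}$, and (\ref{error}) is trivial on $\{r\geq r_0\}$. For $t<0$ it differs from $\Psi_b-\ddb(\zeta(s/\epsilon)\psi)$ by a smooth compactly supported form $[\,\cdot\,,\cdot\,]$, which is $\ddb$-exact by \S2.2. Q.E.D.

\section{The $C^{2,\alpha}$ Estimate}

We write solutions of (\ref{flow}) as $\Psi=\hat\Psi+h$, so that
\begin{equation}\label{heq}
\p_th=\ddb\big(Q(\hat\Psi+h)-Q(\hat\Psi)\big)+\EE,\qquad dh=0 .
\end{equation}
For $0<\delta<\frac12$ and $\frac52(j-1)<q<4j-4$, define the weight
\[
w_q=R^q(R/\rho)^{2+\delta}.
\]
Since $\rho\geq C^{-1}R^j$, and by (\ref{error}),
\begin{equation}\label{weight}
w_q\leq CR^{\,q-(j-1)(2+\delta)},\qquad \EE=O\big(R^{\,4j-4-q}\,w_q\,\rho^{-2}\big).
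\end{equation}
Both exponents of $R$ are positive. We fix $\alpha=\frac12$.

\begin{theorem}\label{schauder}
Let $w=\ep w_q$, where $\ep>0$ is fixed and sufficiently small. Let $h$ solve (\ref{heq}) on an interval $[t_0,t_1]$ not containing $0$, with $|h|\leq w$. Assume that $h(t_0)$ is bounded by $C_0w$ in $C^{2,\alpha}$ at scale $\rho$. Then $h$ is bounded by $Cw$ in parabolic $C^{2,\alpha}$ at scale $\rho$, with $C$ independent of $t_0,t_1$. In particular,
\begin{equation}\label{dt}
\rho|\nabla h|+\rho^2|\nabla^2h|+\rho^2|\p_th|\leq Cw .
\end{equation}
Moreover $h=O(w)$ where $t-t_0\geq\rho^2$, and everywhere if $h(t_0)=O(w)$.
\end{theorem}

\noindent{\it Proof.} Work on a backward parabolic cylinder whose radius is a small fixed multiple of $\rho$, truncated at $t_0$, and rescale it to unit size. On it, $\rho$ and $w$ vary by bounded factors. There are coordinates as in (\ref{coord}) in which the matrix $\hat G$ of $\hat\Psi$ is uniformly positive, and $\hat G$, $\p_t\hat G$ are bounded with all their spatial derivatives. In these coordinates,
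\[
(\p_t-\hat G^{c\bar d}\p_c\p_{\bar d})h=h*\nabla^2h+\nabla h*\nabla h+\nabla\hat G*\nabla h+\nabla^2\hat G*h+\EE ,
\]
and $\EE=O(w)$ by (\ref{weight}). Apply the local parabolic $L^m$ estimate \cite{LSU} with a fixed $m>16$, together with $\|\nabla h\|^2_{L^{2m}}\leq C\|h\|_{L^\infty}\|h\|_{W^{2,m}}$. Since $|h|\leq C\ep$, the two quadratic terms are absorbed, by the usual iteration over nested cylinders, when $\ep$ is small. This bounds $h$ and $\nabla h$ by $Cw$ in $C^\alpha$. The Schauder estimates give the rest. Q.E.D.

\medskip
In particular, a solution can be continued as long as $|h|\leq w$ and $t$ stays away from $0$.

\section{The $C^0$ Estimate}

The estimate holds only after finitely many modes have been removed, and we begin by describing them. Trivialize the bundle of real $(2,2)$-forms on $(Y,\om_0)$ by parallel transport along rays. By the Weitzenb\"ock formula,
\[
-\Delta_d=\p_r^2+5r^{-1}\p_r-r^{-2}{\cal L},
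\]
where ${\cal L}$ is a self-adjoint elliptic operator on the link. If ${\cal L}\phi=(\lambda^2-4)\phi$, then $h=r^{-2}f(r,t)\phi$ solves $\p_th=-\frac12\Delta_dh$ exactly when
\begin{equation}\label{bessel}
f_t=\tfrac12\big(f_{rr}+r^{-1}f_r-\lambda^2r^{-2}f\big).
\end{equation}

\begin{lemma}\label{spec}
The operator ${\cal L}+4$ is nonnegative, so we may take $\lambda\geq0$. Its kernel is one-dimensional, and corresponds to $r^{-2}\phi=\om_0\wedge\eta$.
\end{lemma}

All lemmas are proved in \S5.2. With $\tau=-t$ and the Laguerre polynomials $L_i^{(\lambda)}$, we call
\[
e(t)=r^{\lambda-2}\,\tau^iL_i^{(\lambda)}(r^2/2\tau)\,\phi,\qquad i=0,1,2,\dots,
\]
a {\it mode} of degree $d=\lambda+2i-2\geq-2$. Here $\phi$ runs through an orthonormal eigenbasis of ${\cal L}$. The modes solve $\p_te=-\frac12\Delta_de$. For each $\tau>0$ they form a complete orthogonal system for
\[
(u,v)_\tau=\tau^{-3}\int_Y\langle u,v\rangle_{\om_0}\,e^{-r^2/2\tau}\,dV_{\om_0},
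\]
and $\|e(t)\|_\tau$ is a constant multiple of $\tau^{d/2}$.

Fix $\delta\in(0,\frac12)$ smaller than every positive $\lambda$. Fix $p\in(4j-5,4j-4)$ which is not the degree of a mode, and put $w=\ep w_p$. We take $\ep$ so small that Theorem \ref{schauder} applies to $w$ and, when $j\geq3$, to $4\ep w_{p-1/4}$.

Let $\UU$ be the space of {\it closed} linear combinations of modes of degree less than $p$. It is finite-dimensional and invariant under parabolic dilations. So it has a basis $v_1,\dots,v_m$ in which each $v_a$ has a single degree $d_a<p$.

\begin{lemma}\label{dense}
There are smooth real $(1,1)$-forms $\psi_1,\dots,\psi_m$, compactly supported in $Y$, such that $(\ddb\psi_a,v_b(-1))_1=\delta_{ab}$.
\end{lemma}

For small $t_0<0$ and $c\in{\bf R}^m$, we take the initial value
\begin{equation}\label{init}
h(t_0)=|t_0|^{2+p/2}\,D^*_{|t_0|^{-1/2}}\sum_ac_a\,\ddb\psi_a .
\end{equation}
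It is supported where $r^2$ is comparable to $|t_0|$. If $|h(t_0)|\leq w$, then $|c|\leq C$ and $h(t_0)=O(w)$. We also define $P(t)\in{\bf R}^m$ by
\[
P_a(t)=\big({\bf 1}_{\{|t|^{3/4}\leq r\leq|t|^{1/4}\}}\,h(t),\ v_a(t)\big)_{|t|}.
\]

\begin{theorem}\label{C0}
The following holds if $|t_0|$ is sufficiently small. Let $h$ solve (\ref{heq}), (\ref{init}) on $[t_0,t_1]$, $t_1<0$. If $|h|\leq w$ on $X\times[t_0,t_1]$ and $P(t_1)=0$, then $|h|\leq\frac12w$ on $X\times[t_0,t_1]$.
\end{theorem}

The proof uses two more lemmas, one on the resolution and one on the cone.

\begin{lemma}\label{liouville}
Let $k\neq0$, and let $h$ be a closed solution of (\ref{lin}) for the metric $\om_k$, with $|\nabla^lh|\leq C\rho^{-2-\delta-l}$ for $l\leq2$. Suppose either that $h$ has zero initial value, or that it is defined for all $t\leq0$ and $h=O(\rho^{-2-\delta})$. Then $h=0$.
\end{lemma}

\begin{lemma}\label{cone}
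Let $h$ be a closed solution of (\ref{lin}) on $Y\times I$, where $I\subset(-\infty,0)$ is an interval. Assume that $|h|+r|\nabla h|\leq Cr^{-2-\delta}(1+r)^K$ for some $K$, locally uniformly in $t$, and that
\begin{equation}\label{flux}
\frac{d}{dt}\int_Yh\wedge\varphi\eta=\int_Y\Lambda h\wedge\ddb(\varphi\eta)
\end{equation}
for every smooth $\varphi(r)$ which is constant near $0$ and vanishes for large $r$. Then the coefficients in the expansion $h(t)=\sum_ec_e\,e(t)$ do not depend on $t$.
\end{lemma}

\subsection{Proof of Theorem \ref{C0}}

Suppose that the theorem fails along a sequence $t_0\to0$. Then each solution has a point $(\bar x,\bar t)$ where $|h|>\frac12w$. We suppress the index of the sequence and pass to subsequences freely.

\smallskip
{\it Step 1: locating the point.} Let $\vartheta>0$ be a small fixed constant. Suppose $|\bar t|<\vartheta r(\bar x)^2$, and put $t'=\max(t_0,-\vartheta r(\bar x)^2)$. On $[t',\bar t]$, the weight and the metric at $\bar x$ change by factors within $C\vartheta$ of $1$. By (\ref{dt}), $h$ changes by at most $C\vartheta w$. Hence $|h|>\frac14w$ at $(\bar x,t')$. If $t'=t_0$, then $\bar x$ lies in the support of (\ref{init}). Replacing $\bar t$ by $t'$, we may assume in all cases that
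\begin{equation}\label{point}
|h|>\tfrac14w\ \text{ at }(\bar x,\bar t),\qquad r(\bar x)^2\leq C|\bar t| .
\end{equation}
Let $\bar k,\bar\rho,\bar R,\bar w$ be the values of $k,\rho,R,w$ at this point. Then $\bar R^2$ is comparable to $|\bar t|$, and $|\bar k|\leq\bar\rho^2\leq C|\bar t|$. There are three cases:
\[
{\rm(A)}\ \ \bar\rho^2\leq C|\bar k|,\qquad
{\rm(B)}\ \ \bar k/\bar\rho^2\to0\ \text{ and }\ \bar\rho^2/\bar t\to0,\qquad
{\rm(C)}\ \ \bar\rho^2\geq C^{-1}|\bar t| .
\]

{\it Step 2: blow-up.} In cases (A) and (B), let $\ell=\bar\rho$ and use the time variable $(t-\bar t)/\ell^2$, restricted to $t\leq\bar t$. In case (C), let $\ell=|\bar t|^{1/2}$ and use the time variable $t/\ell^2$. Set
\[
\tilde h=\bar w^{-1}\ell^{-4}D_\ell^*h .
\]
By (\ref{close}), $\ell^{-4}D_\ell^*\hat\Psi$ converges locally to a time independent form $\Psi_\kappa$. We have $\kappa\neq0$ in case (A), and $\kappa=0$ otherwise. By (\ref{weight}), $\bar w\to0$ and the rescaled error tends to $0$. So by Theorem \ref{schauder} and (\ref{Qexp}), $\tilde h$ converges locally to a closed solution $h_\infty$ of (\ref{lin}), on the resolution in case (A) and on $Y$ otherwise. The convergence holds up to the initial time when this stays finite. By (\ref{point}), $h_\infty\neq0$.

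\smallskip
{\it Step 3: the conservation law.} We claim that $h_\infty$ satisfies (\ref{flux}) in cases (B) and (C). Since $\eta$ is a closed current on the resolution, (\ref{heq}) gives the exact identity
\begin{equation}\label{exact}
\frac d{dt}\int h\wedge\varphi\eta=\int\big(Q(\hat\Psi+h)-Q(\hat\Psi)\big)\wedge\ddb(\varphi\eta)+\int\EE\wedge\varphi\eta .
\end{equation}
We use it with $\varphi(r/\ell)$, rescale, and integrate in time. The first integrand on the right is supported in a fixed compact subset of $Y$, and converges to $\Lambda h_\infty\wedge\ddb(\varphi\eta)$.

For the other two terms, let $\tilde k=k/\ell^2$. After integration over the link, the measure $|\eta|\,dV$ of $\om_{\tilde k}$ is at most $C(\sigma+|\tilde k|)\,d\sigma$. On the support of $\varphi$ we have $|\tilde h|\leq C(\sigma+|\tilde k|)^{-1-\delta/2}$. So the region $\{r\leq r_1\}$ contributes at most $C(r_1^2+|\tilde k|)^{1-\delta/2}$ to $\int\tilde h\wedge\varphi\eta$, and the left side converges. By (\ref{error}), the rescaled error is at most $C\bar R^{\,4j-4-p}(\sigma+|\tilde k|)^{-2}$. The last term is thus bounded by
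\begin{equation}\label{log}
C\bar R^{\,4j-4-p}\big(1+\big|\log|\tilde k|\big|\big)\leq C\bar R^{\,4j-4-p}\,|\log\bar R|\to0 .
\end{equation}
This proves the claim.

\smallskip
{\it Step 4: the three cases.} In cases (A) and (B), $R/\bar R\to1$ locally uniformly. So $h_\infty$ is bounded by $C\rho^{-2-\delta}$, with the derivative bounds of Theorem \ref{schauder}. The support of (\ref{init}) moves off to infinity. Hence $h_\infty$ is either ancient or has zero initial value.

\smallskip
{\it Case (A).} Lemma \ref{liouville} gives $h_\infty=0$.

\smallskip
{\it Case (B).} Translate time by $-1$ and apply Lemma \ref{cone}. If the initial value is zero, all $c_e$ vanish. If $h_\infty$ is ancient, then $|c_e|\tau^{d/2}\leq C\tau^{-(2+\delta)/2}$ for all large $\tau$. Since $d\geq-2$, again all $c_e$ vanish.

\smallskip
{\it Case (C).} The time interval has endpoints
\[
t_-=\lim t_0/|\bar t|\in[-\infty,-1],\qquad t_+=\lim t_1/|\bar t|\in[-1,0].
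\]
We have $|h_\infty|\leq CR^p(R/r)^{2+\delta}$, and so
\begin{equation}\label{gauss}
\|h_\infty(t)\|_\tau\leq C\tau^{p/2}.
\end{equation}
By Lemma \ref{cone}, $\tau^{-d_a}(h_\infty,v_a)_\tau$ is constant. If $t_+=0$, it vanishes by (\ref{gauss}), because $d_a<p$. If $t_+<0$, it vanishes by $P(t_1)=0$ and dominated convergence; note that $Q(\hat\Psi)$ is uniformly equivalent to $\om_0$ on the region defining $P$. Thus $h_\infty(t)$ is orthogonal to $\UU$ at all times.

If $t_-$ is finite, then $h_\infty(t_-)$ is a dilate of a combination of the forms $\ddb\psi_a$. By Lemma \ref{dense} it is zero, and so $h_\infty=0$. If $t_-=-\infty$, then letting $\tau\to\infty$ in (\ref{gauss}) shows that $c_e=0$ whenever $d>p$. Since $h_\infty$ is closed, it belongs to $\UU$, and again $h_\infty=0$.

\smallskip
In each case we have reached a contradiction. Q.E.D.

\subsection{Proofs of the lemmas}

{\it Proof of Lemma \ref{spec}.} Let $({\cal L}+4)\phi=\nu\phi$ with $\phi$ of unit norm, and let $h=r^{-2}f(r)\phi$ with $f$ compactly supported in $(0,\infty)$. Then
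\[
\int_Y|dh|^2+|d^*h|^2=\int_0^\infty\big(f_r^2+\nu r^{-2}f^2\big)\,r\,dr .
\]
Take $f=\zeta(|\log r|/L)$ and let $L\to\infty$. The integral of $f_r^2$ tends to $0$, so $\nu\geq0$. If $\nu=0$, then $r^{-2}\phi$ is closed and coclosed. Its Hodge dual is a dilation invariant $2$-form $\beta_2+d\log r\wedge\beta_1$, with $\beta_1,\beta_2$ forms on the link. Being closed and coclosed means that $d\beta_1=d\beta_2=0$, $d^*\beta_1=0$, and $d^*\beta_2=\pm2\beta_1$. The link has $b_1=0$ and $b_2=1$. So $\beta_1=0$, and $\beta_2$ lies in a one-dimensional space.

Conversely, $\eta$ is closed, primitive, and dilation invariant. Thus $\om_0\wedge\eta=-*\eta$ is closed and coclosed, of size $r^{-2}$. Q.E.D.

\bigskip
\noindent{\it Proof of Lemma \ref{dense}.} It suffices to approximate each $v_a(-1)$ in the norm $\|\cdot\|_1$ by forms $\ddb\psi$ with $\psi$ compactly supported in $Y$. The $v_a$ are polynomials in $t$. Their coefficients are closed homogeneous forms, of size $r^\nu$ with $\nu\geq-2$. The complex span of these coefficients is finite-dimensional and invariant under ${\bf C}^*$. So it is enough to treat a closed $(2,2)$-form $v$ with
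\[
L_\xi v=a\,v,\qquad L_{\bar\xi}v=b\,v,\qquad a+b=\tfrac23(4+\nu)>0,\quad a-b\in{\bf Z}.
\]
After conjugation we may assume $a>0$. The $(1,2)$-form $u=\iota_\xi v$ satisfies
\[
\p u=a\,v,\qquad \bar\p u=0,\qquad \bar\p\iota_{\bar\xi}u=b\,u .
\]
If $b\neq0$, then $u$ is $\bar\p$-exact. If $b=0$, then $a$ is a positive integer. The $\bar\p$-closed form $u-\bar\p(y\,\iota_{\bar\xi}u)=u-\bar\p y\wedge\iota_{\bar\xi}u$ has the same weights as $u$, and is annihilated by $\iota_{\bar\xi}$. It is therefore a $(0,2)$-form on $\PP^1\times\PP^1$ with values in ${\cal F}\otimes\OO(a,a)$, where ${\cal F}$ is an extension of $\OO$ by the cotangent bundle. The group $H^2$ vanishes for $\OO(a,a)$, $\OO(a-2,a)$, and $\OO(a,a-2)$. Hence this form is $\bar\p$ of a form with the same weights.

In both cases $v=\ddb\psi$, with $\psi=O(r^{\nu+2}(1+|\log r|))$. Cut $\psi$ off where $r$ is comparable to $\epsilon$ and to $\epsilon^{-1}$. Since $\nu>-3$, the resulting forms $\ddb\psi_\epsilon$ converge to $v$ in $\|\cdot\|_1$ as $\epsilon\to0$. Taking real parts completes the proof. Q.E.D.

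\bigskip
\noindent{\it Proof of Lemma \ref{liouville}.} The real dimension is $6$, so $J(t)=\int|d^*h|^2$ is finite and bounded. The decay assumed allows integration by parts, and $\dot J=-4\int|\p_th|^2$. If the initial value is zero, then $J\equiv0$, so $h$ is constant in time and vanishes.

Suppose $h$ is ancient. Then $\int|\p_th|^2$ is integrable in time. It is also nonincreasing, since $\p_th$ solves (\ref{lin}). Hence $\p_th=0$ and $dd^*h=0$. Integrating by parts over $\{r\leq L\}$ leaves a boundary term of size $L^{-2\delta}$, so $d^*h=0$.

The $2$-form $\beta=*h$ is closed, coclosed, and $O(\rho^{-2-\delta})$. Integration along rays from infinity gives a primitive which is $O(\rho^{-1-\delta})$ outside a compact set. Since $H^2_c(N)\cong H_4(N)=0$, we get $\beta=d\gamma$ globally, with $\gamma=O(\rho^{-1-\delta})$. On an asymptotically conical $6$-manifold, the scalar Laplacian is an isomorphism between the H\"older spaces of weights $-\delta$ and $-2-\delta$ for $0<\delta<4$; see \cite{CH}. We may therefore change $\gamma$ by an exact form with the same decay so that $d^*\gamma=0$. Then $\gamma$ is harmonic. Since $\om_k$ is Ricci-flat, $|\gamma|^2$ is subharmonic. It tends to $0$ at infinity, so $\gamma=0$. Q.E.D.

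\bigskip
\noindent{\it Proof of Lemma \ref{cone}.} Let $r^{-2}f\phi$ be the component of $h$ along an eigensection $\phi$. Then $f$ solves (\ref{bessel}), and $|f|+r|f_r|\leq Cr^{-\delta}$ near $0$. Up to a constant factor,
\[
c_e(t)=\int_0^\infty f\,\varphi_e\,r\,dr,\qquad
\varphi_e=\tau^{-1-\lambda-i}\,r^\lambda L_i^{(\lambda)}(r^2/2\tau)\,e^{-r^2/2\tau}.
\]
The function $\varphi_e$ is a multiple of $\p_\tau^i(\tau^{-1-\lambda}r^\lambda e^{-r^2/2\tau})$, so it solves the adjoint of (\ref{bessel}). Thus $\dot c_e$ is a multiple of the limit of $r(f_r\varphi_e-f\p_r\varphi_e)$ at $r=0$. If $\lambda>0$, this is bounded by $Cr^{\lambda-\delta}$ and tends to $0$.

If $\lambda=0$, then by Lemma \ref{spec}, $\int h\wedge\varphi\eta$ is a fixed nonzero multiple of $\int f\varphi\,r\,dr$. For $(2,2)$-forms we have $\Lambda h_1\wedge h_2=h_1\wedge\Lambda h_2$. So by (\ref{radial}), the law (\ref{flux}) says that
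\[
\frac d{dt}\int_0^\infty f\varphi\,r\,dr=\frac12\int_0^\infty f\,(\varphi_{rr}+r^{-1}\varphi_r)\,r\,dr .
\]
This extends to every smooth function $\varphi$ of $r^2$ with Gaussian decay. Indeed, replacing $\varphi$ by $\varphi-\zeta(r/\epsilon)(\varphi-\varphi(0))$ changes its Laplacian by a bounded function supported in $\{r\leq2\epsilon\}$. Applying the identity to $\varphi_e$ gives $\dot c_e=0$. Q.E.D.

\section{Degeneration in Finite Time}

We now prove Theorem \ref{main1}. Fix $t_0$ as in Theorem \ref{C0}, and $t'\in(t_0,0)$. Let ${\cal W}\subset{\bf R}^m\times[t_0,t']$ be the set of $(c,t_1)$ such that the solution of (\ref{heq}), (\ref{init}) exists on $[t_0,t_1]$ and satisfies $|h|<w$ there. This set is bounded and relatively open, and $(c,t_1)\mapsto P(t_1)$ is continuous on it.

The zero set of $P$ in ${\cal W}$ is compact. Indeed, the corresponding solutions satisfy $|h|\leq\frac12w$ by Theorem \ref{C0}. By Theorem \ref{schauder}, any sequence of them subconverges smoothly to a solution with the same bound.

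It follows that the Brouwer degree of $P$ on the slice of ${\cal W}$ at time $t_1$ does not depend on $t_1$. At $t_1=t_0$ the slice is a neighborhood of $0$, and $P_a=|t_0|^{(p+d_a)/2}c_a$. So the degree is $1$, and $P$ has a zero with $t_1=t'$. Letting $t'\to0$ and taking a limit of the parameters $c$, we obtain a solution on $[t_0,0)$ with
\begin{equation}\label{final}
|h|\leq\tfrac12w,\qquad h=O(w).
\end{equation}

By Theorem \ref{approx} and (\ref{init}), the class and the initial value are as stated. By (\ref{close}), (\ref{weight}), and (\ref{final}), the metric $\om(t)=Q(\Psi(t))$ is uniformly equivalent to $Q(\hat\Psi(t))$, and near $\Sigma$
\begin{equation}\label{profile}
\om(t)=\om_{k(t)}+O(R^{\,\gamma})
\end{equation}
for some $\gamma>0$. On $\Sigma$ we have $R=|t|^{1/2}$, so the area of $\Sigma$ is $(2\pi+o(1))|t|^j$. Also $k^{-1}D_{\sqrt k}^*\,\om(t)\to\om_1$ smoothly on compact subsets of $N$. Since $\om_1$ is not flat and $|Rm|\leq C\rho^{-2}$, this proves (a). Part (b) follows from the uniform equivalence and $\|\Omega_N\|_{\om_k}=\frac12$.

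By (\ref{final}) and the equation, $\Psi(t)$ converges smoothly on $X\setminus\Sigma$ to a closed positive form $\hat\Psi(0)+h(0)$, with
\begin{equation}\label{h0}
|h(0)|\leq\tfrac12\ep r^p,\qquad h(0)=O(r^p).
\end{equation}
The set $\{r\leq r_1\}$ has $\om(t)$-diameter at most $C(r_1+\sqrt k)$, and the limit metric is uniformly equivalent to $\om_0$ near the node. This gives (c). Translating time and undoing the scaling of $\Psi_b$ completes the proof. Q.E.D.

\medskip
The quadratic equation (\ref{coord}) also describes the flow of \cite{PPZ5} in any dimension $n\geq3$, and it is compatible with adding a constant block to $G$. Products with flat tori therefore give finite time singularities on K\"ahler manifolds in every such dimension.

\section{Continuation Through the Flop}

It remains to prove Theorem \ref{main2}. Now $j\geq3$ is odd, so $p>7$, and $k(t)<0$ for $t>0$. We use the weight $w'=4\ep w_{p-1/4}$.

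\subsection{The initial value}

We first show that $h(0)$ extends across $\Sigma'$. Let $\mu$ denote the fiber norm on $N'$, so that $r$ is a multiple of $\mu^{2/3}$. By (\ref{h0}) and homogeneity, in holomorphic coordinates on $N'$ the $l$-th derivatives of the coefficients of $h(0)$ are bounded by $C\mu^{\frac23(4+p)-4-l}$. Since $p>7$, $h(0)$ is a closed form of class $C^3$ on $X'$. The same argument applies uniformly to the rescaled forms $\ell^{-4-p}D_\ell^*h(0)$. Taking $\ell^2=|k(t_0)|$, we see that at any small time $t_0>0$, $h(0)$ is bounded by $C\rho^p$ in $C^3$ at scale $\rho$, with $C$ independent of $t_0$.

By elliptic theory for Bott-Chern cohomology, $h(0)$ is the sum of a smooth closed form and $\ddb$ of a form of class $C^{4,3/4}$. So it is a limit in $C^{2,\alpha}$ of smooth closed forms. For each small $t_0>0$, let $h(t_0)$ be a sufficiently close approximation of this kind. Then $h(t_0)$ satisfies the hypothesis of Theorem \ref{schauder} for the weight $w'$, and
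\begin{equation}\label{fwd}
|h(t_0)|\leq CR^{1/4}w',\qquad |h(t_0)|\leq\tfrac14w' .
\end{equation}
The second inequality follows from the first where $r$ is small, and from (\ref{h0}) elsewhere.

\subsection{The forward estimate}

\begin{theorem}\label{forward}
There is $t_*>0$ with the following property. If $0<t_0<t_1\leq t_*$, and the solution of (\ref{heq}) with the above initial value satisfies $|h|\leq w'$ on $X'\times[t_0,t_1]$, then $|h|\leq\frac12w'$ there.
\end{theorem}

\noindent{\it Proof.} Otherwise there is a sequence with $t_1\to0$, and points $(\bar x,\bar t)$ where $|h|>\frac12w'$. If $\bar t/r(\bar x)^2\to0$, then (\ref{dt}) and (\ref{fwd}) give $|h|\leq(\frac14+o(1))w'$ at $(\bar x,\bar t)$, which is impossible. So $r(\bar x)^2\leq C\bar t$.

We now repeat Steps 2 and 3 of \S5.1, with $N'$, $w'$, $p-\frac14$ in place of $N$, $w$, $p$. By the first inequality in (\ref{fwd}), the rescaled initial values tend to $0$ locally. Cases (A) and (B) are excluded exactly as before.

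In case (C), the rescaled time $\tilde t=t/\bar t$ has limiting range $[t_-,1]$ with $t_-\geq0$. The factor $|\log\bar R|$ in (\ref{log}) becomes $|\log\bar R|+|\log\tilde t\,|$. This is integrable in $\tilde t$, so (\ref{flux}) still holds. Since $h_\infty(t_-)=0$, Lemma \ref{cone}, applied after translating time by $-2$, gives $h_\infty=0$. This is a contradiction. Q.E.D.

\medskip
By continuity and Theorem \ref{schauder}, these solutions exist on $[t_0,t_*]$ and satisfy $|h|\leq\frac12w'$. As $t_0\to0$, they subconverge to a smooth solution on $X'\times(0,t_*]$ with the same bound. The parabolic $C^{2,\alpha}$ estimates hold up to the initial time. So on $X'\setminus\Sigma'$ the limit attains the value $\hat\Psi(0)+h(0)$ at $t=0$. Together with the solution of \S6, it solves the strictly parabolic system (\ref{coord}) across $t=0$, and it is therefore smooth there.

Near $\Sigma'$, the estimate (\ref{profile}) holds with two derivatives, and with all derivatives where $\rho^2\leq t/2$. Properties (a)--(c) follow as in \S6. This proves Theorem \ref{main2}. Q.E.D.

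\end{document}
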